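\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\title{Global rigidity of partially hyperbolic actions without volume or accessibility hypotheses}
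\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a semisimple Lie group whose simple factors have real rank at least two. Damjanovi\'c, Spatzier, Vinhage and Xu proved that a totally partially hyperbolic, accessible, volume preserving $G$-action is finitely covered by a bi-homogeneous action. We show that the invariant volume exists automatically, and that accessibility can be replaced by the existence of a dense orbit. We also prove the classification from a single partially hyperbolic element whose center derivative and Jacobian grow subexponentially. This covers volume preserving actions with one Anosov element. Finally, we construct Anosov actions, and accessible partially hyperbolic actions of every such $G$, that preserve no volume. So the hypotheses ``totally'' and ``volume preserving'' cannot both be dropped.
\end{abstract}

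\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Zimmer program asks how far smooth actions of higher rank semisimple Lie groups and their lattices can be from algebraic ones. In low dimensions lattices essentially do not act \cite{BFH}. In high dimensions the blow-ups of Katok and Lewis \cite{KL} show that an algebraic model on the whole manifold requires a further hypothesis, and uniform hyperbolicity is the most studied one. Goetze and Spatzier \cite{GS} classified volume preserving Cartan actions under restrictions on the rank and on the multiplicities of weights. Brown, Rodriguez Hertz and Wang \cite{BRHW} treated Anosov actions of lattices on nilmanifolds.

For connected groups, the strongest result we know of is due to Damjanovi\'c, Spatzier, Vinhage and Xu \cite[Theorem 2.5]{DSVX}. They obtain a bi-homogeneous model from three hypotheses on a split Cartan subgroup $A$: a dense set of elements of $A$ is partially hyperbolic with a common center, one of these elements is accessible, and $A$ preserves a volume. They conjecture in \cite[\S2.5]{DSVX} that each hypothesis can be weakened or removed. More recently, Lee and Maldonado \cite{LM} classified volume preserving lattice actions containing an Anosov diffeomorphism. Rodriguez Hertz and Wang \cite{RHW} found homogeneous models on an open dense set for real-analytic lattice actions with an ergodic volume. Both works start from an invariant volume. Arosemena Serrato \cite{AS} constructs an invariant measure for locally free actions with orbits of codimension one.

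In this paper we take up all three hypotheses. The first one implies the third. The second can be replaced by the requirement that continuous invariant functions be constant. The first can be replaced by a condition on a single element: it should be partially hyperbolic with subexponential center and subexponential Jacobian. On the other hand, the most optimistic statement, that one accessible partially hyperbolic element forces an algebraic model, is false. It fails even for Anosov elements.

Our proof does not use the classification of abelian actions on which \cite{DSVX} rests. We show that the measurable reduction in Zimmer's cocycle superrigidity theorem is smooth, for every smooth $G$-vector bundle over the manifold. Continuous versions of superrigidity go back to Zimmer and to Feres and Labourie \cite{FL}. Working with all bundles lets us apply the result to jets, and this controls the center direction when there is no accessibility.

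Several ideas come from earlier work. The use of shadowing to control a cocycle without fiber bunching is due to Kalinin \cite{Ka}, Butler \cite{Bu}, and DeWitt and Gogolev \cite{DG}, all over hyperbolic systems. The estimates in Section \ref{sec:uniform} follow their pattern. Decay of matrix coefficients and recurrence along Weyl chamber walls were brought into rigidity theory by Katok and Spatzier \cite{KS1,KS2}. Deducing equidistribution of unstable discs from mixing is Margulis' thickening argument, see \cite{KM}. Smoothness of homogeneous graphs \cite{RSS} is used in \cite{DSVX} along coarse Lyapunov leaves. The last step, from an invariant coframe to a Lie group, is classical, and versions of it appear in \cite{LM,RHW}.

\section{Results}

\subsection{Partially hyperbolic actions}
Throughout, $G$ is a connected semisimple Lie group with finite center, and each of its simple factors has real rank at least two. It acts by $C^\infty$ diffeomorphisms on a closed connected manifold $X$. We fix a Cartan decomposition $\mf g=\mf k_G\oplus\mf p$, the corresponding maximal compact subgroup $K_G$, and a split Cartan subgroup $A=\exp\mf a$ with $\mf a\subset\mf p$. For $a\in A$, let $G_a$ be the product of the simple factors in which $a$ has a nontrivial component. We also fix a smooth volume $m$ on $X$, which need not be invariant.

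A diffeomorphism is \emph{partially hyperbolic} if it preserves a dominated splitting $TX=E^s\oplus E^c\oplus E^u$, with $E^s\neq0$ uniformly contracted and $E^u\ne0$ uniformly expanded. Its \emph{accessibility classes} are the smallest nonempty sets saturated by both the stable foliation $W^s$ and the unstable foliation $W^u$. It is \emph{accessible} if there is only one class. It is \emph{essentially accessible} if every measurable union of classes is null or conull for $m$.

\begin{definition}[\cite{DSVX}]
The action is \emph{totally partially hyperbolic} if a dense set of elements of $A$ are partially hyperbolic with one and the same center bundle $E^c$.
\end{definition}

A continuous linear cocycle $\tau$, with iterates $\tau_n$, is \emph{subexponential} if for each $\ve>0$ there is $C_\ve$ such that $\|\tau_n(x)^{\pm1}\|\le C_\ve e^{\ve n}$ for all $x$ and all $n\geq0$. We consider three properties of an element $a\in A$.
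\begin{itemize}
\item[(SC)] $a$ is partially hyperbolic and $Da|_{E^c}$ is subexponential.
\item[(SJ)] The Jacobian of $a$ with respect to $m$ is subexponential.
\item[(IND)] Every continuous $G_a$-invariant function on $X$ is constant.
\end{itemize}
Property (SJ) holds if $a$ preserves a volume. Property (IND) holds if $G_a$ has a dense orbit. It also holds if $a$ is essentially accessible or has a dense accessibility class, because a continuous $a$-invariant function is constant on stable and unstable leaves.

\subsection{Bi-homogeneous actions}
Let $H$ be a Lie group with a cocompact lattice $\Lambda$. Suppose that $G$, or a finite cover of $G$, maps to $H$ with image centralizing a compact subgroup $K$ which acts freely on $H/\Lambda$. Left translation on $K\backslash H/\Lambda$ is then called a \emph{bi-homogeneous} action. The action on $X$ is \emph{finitely covered} by it if there is an equivariant $C^\infty$ finite covering $K\backslash H/\Lambda\to X$.

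\subsection{Rigidity for semisimple group actions}

\begin{theorem}\label{thm:total}
Let $G\curvearrowright X$ be totally partially hyperbolic.
\begin{enumerate}
\item $G$ preserves a volume with positive H\"older density.
\item If every continuous $G$-invariant function on $X$ is constant, then the action is finitely covered by a bi-homogeneous action. This applies in particular if $G$ has a dense orbit or an essentially accessible element.
\end{enumerate}
\end{theorem}

For totally partially hyperbolic actions, part (2) is the essential accessibility conjecture of \cite[\S2.5.3]{DSVX}. Part (1) is the invariant volume conjecture of \cite[\S2.5.6]{DSVX}, with a H\"older density in general and a smooth one in case (2). Nontrivial bi-homogeneous actions are totally partially hyperbolic. So among nontrivial actions with a dense orbit, total partial hyperbolicity characterizes the bi-homogeneous ones up to finite covers. Some hypothesis is needed in (2), since one may multiply by a trivial action on any manifold.

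We deduce Theorem \ref{thm:total} from a statement about one element.

\begin{theorem}\label{thm:one}
If some $a\in A$ satisfies {\rm(SC)}, {\rm(SJ)} and {\rm(IND)}, then the action is finitely covered by a bi-homogeneous action.
\end{theorem}

Call a regular element $a\in A$ \emph{Anosov} if it is partially hyperbolic and $E^c$ is the tangent bundle to the orbits of the centralizer $Z_G(A)$.

\begin{corollary}\label{cor:anosov}
Suppose that $g\in G$ preserves a volume and that either
\begin{enumerate}
\item $g$ is an Anosov element of $A$, or
\item $g$ is partially hyperbolic and essentially accessible, and $Dg|_{E^c}$ is subexponential.
\end{enumerate}
Then the action is finitely covered by a bi-homogeneous action.
\end{corollary}

The next result shows that (SJ) cannot be omitted from Theorem \ref{thm:one}.

\begin{theorem}\label{thm:examples}
\begin{enumerate}
\item The group $SL(6,\R)\times SL(3,\R)\times SL(3,\R)$ has a locally free action on a closed manifold with an accessible Anosov element and no invariant probability measure.
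\item Every $G$ as above has a locally free action on a closed manifold with an accessible partially hyperbolic element $a\in A$ and no absolutely continuous invariant probability measure. For $G=SL(n,\R)$, $n\ge3$, one can arrange that $a$ is isometric on $E^c$.
\end{enumerate}
\end{theorem}

These actions are not finitely covered by bi-homogeneous ones, and by Theorem \ref{thm:total}(1) they are not totally partially hyperbolic. They therefore disprove the conjectures of \cite[\S\S2.5.2, 2.5.4, 2.5.6]{DSVX} in the generality in which they are stated. They also show that the word ``totally'' is needed in the conjecture of \cite[\S2.5.3]{DSVX}.

\subsection{Rigidity for cocycles}
A \emph{$G$-bundle} is a $C^\infty$ real vector bundle $\mc E\to X$ together with a $C^\infty$ lift of the action by linear maps $g_x:\mc E_x\to\mc E_{gx}$. From now on we replace $G$ by a finite cover to which all finite-dimensional representations of $\mf g$ integrate.

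\begin{theorem}\label{thm:smooth}
Suppose that some $a\in A$ satisfies {\rm(SC)}, {\rm(SJ)} and {\rm(IND)}, and let $\mc E$ be a $G$-bundle. Then there are a representation $\rho:G\to GL(V)$, a compact group $K_0\subset GL(V)$ centralizing $\rho(G)$, and a $C^\infty$ principal $K_0$-bundle of frames $f:V\to\mc E_x$ which is invariant under
\begin{equation}\label{eq:twisted}
g\cdot f=g_x\circ f\circ\rho(g)^{-1}.
\end{equation}
\end{theorem}

\subsection{Questions}
Three natural problems are not settled here.

\begin{question}
Does Corollary \ref{cor:anosov}(2) hold for an accessible $g$ with no condition on its center?
\end{question}

\begin{question}
For an arbitrary totally partially hyperbolic action, is the closure of each accessibility class a submanifold, on which the action is finitely covered by a bi-homogeneous one?
\end{question}

\begin{question}
Is there an example as in Theorem \ref{thm:examples}(1) with $G$ simple?
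\end{question}

\section{Outline of the arguments}

Section \ref{sec:examples} proves Theorem \ref{thm:examples} and is independent of the rest. Part \ref{part:background} collects known tools and proves two lemmas, one on nearby unstable discs and one in linear algebra.

Part \ref{part:volume} produces the invariant volume. In Section \ref{sec:jacobian} we show that total partial hyperbolicity implies (SC) and (SJ). The point is that a Weyl reflection is joined to the identity within the centralizer of its wall, and Lyapunov exponents cannot change along such a path. In Section \ref{sec:volume} we show that the projection onto invariant vectors preserves H\"older regularity. Applied to half-densities, this gives the volume. It also gives exponential equidistribution of \emph{every} unstable disc.

Part \ref{part:regularity} proves the main theorems. In Section \ref{sec:continuity} we use equidistribution to shadow any orbit segment by one at whose ends the measurable superrigidity frame has subexponential size. This makes the Oseledets splitting dominated, and continuity of the reduction follows. In Section \ref{sec:smooth} we apply this to jet bundles and obtain smoothness. In Section \ref{sec:model} a minimal reduction of the frame bundle of $X$ turns out to be a homogeneous space.

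Constants $C,c>0$ may change from line to line. They never depend on the base point or on the number of iterates.

\section{Examples}\label{sec:examples}

Inducing from a parabolic subgroup is the standard way to obtain actions without invariant measures, see \cite{NZ}. We choose the action of the parabolic subgroup so that the induced action is uniformly hyperbolic.

\subsection{The construction}
Let $d\ge3$, let $S=SL(d,\R)$, and let $M$ be the additive group of real $d\times d$ matrices. Form $L=(S^4\times\R)\ltimes(M\oplus M)$ using the action
\[
(p,q,p',q',t)\cdot(u,v)=(e^{t}puq^{-1},\,e^{-t}p'vq'^{-1}).
\]
This group has a cocompact lattice $\Lambda$. Indeed, take a central division algebra of degree $d$ over $\Q(\sqrt2)$ which splits at both real places, and a $\Z[\sqrt2]$-order $\mc O$ in it. Then $\mc O$ is a lattice in $M\oplus M$, and its group $\mc O^1$ of units of reduced norm one is a cocompact lattice in $S\times S$ \cite{PR}. Let $\Lambda$ be defined by the conditions
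\[
(p,p'),\,(q,q')\in\mc O^1,\qquad t\in\Z\log(3+2\sqrt2),\qquad (u,v)\in\mc O .
\]

Let $Q_0\subset SL(2d,\R)$ consist of the block upper triangular matrices with diagonal blocks $e^{t/2}p$ and $e^{-t/2}q$, where $p,q\in S$ and $t\in\R$. Put
\[
G_d=SL(2d,\R)\times S\times S,\qquad Q=Q_0\times S\times S .
\]
Identifying the unipotent radical of $Q_0$ with the first copy of $M$ gives $L=Q\ltimes M$, where $M$ now stands for the second copy. Define
\[
X_d=G_d\times_Q(L/\Lambda).
\]
This is a closed connected manifold with a locally free $G_d$-action. It fibers equivariantly over $G_d/Q$, the Grassmannian of oriented $d$-planes in $\R^{2d}$.

Each point of $X_d$ can be written $\xi=[k,\ell]$ with $k\in SO(2d)$ and $\ell\in L/\Lambda$. Since $SO(2d)\cap Q_0$ centralizes $M$, the rule $v\cdot[k,\ell]=[k,v\ell]$ defines an action of $M$ on $X_d$. The two actions give a trivialization $TX_d=X_d\times(\mf g_d\oplus M)$. Let $g=(g_1,g_2,g_3)$ and write $g_1k=k'q_0$ with $k'\in SO(2d)$ and $q_0\in Q_0$. We find
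\begin{equation}\label{eq:example}
g(v\cdot\xi)=(e^{-t}g_2vg_3^{-1})\cdot g\xi,\qquad t=\tfrac2d\log\Jac(g_1|_{k\R^d}).
\end{equation}

\begin{lemma}\label{lem:example}
Let $b=(\exp x,\exp y,\exp z)\in G_d$, with $x,y,z$ nonzero traceless diagonal matrices, and let $\eta=\frac2d\sum_i|x_i|$. Then $b$ is partially hyperbolic and accessible in each of the following cases.
\begin{enumerate}
\item[(i)] $|y_i-z_j|>\eta$ for all $i,j$. In this case $E^c$ is tangent to the orbits of the centralizer of $b$, and $b$ is isometric on it.
\item[(ii)] Each of the numbers $x_i-x_j$, $y_i-y_j$, $z_i-z_j$, $y_i-z_j$ is zero or exceeds $2\eta$ in absolute value.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\mf g_d$ the derivative of $b^n$ is $\Ad(b)^n$. By \eqref{eq:example}, it multiplies the $(i,j)$ entry of $M$ by $e^{n(y_i-z_j)}$ times a factor between $e^{-\eta|n|}$ and $e^{\eta|n|}$. So $b$ is partially hyperbolic. The three bundles are given by the signs of the eigenvalues of $\log\Ad(b)$ and of the numbers $y_i-z_j$.

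The expanding and contracting subgroups of $b$ generate $G_d$, and their orbits lie in unstable and stable leaves. So each accessibility class is $G_d$-invariant. Consider those $v\in M$ for which $\R v$ preserves every class. They form a linear subspace, which is invariant under $S\times S$ by \eqref{eq:example}. It contains the matrix units with $y_i\neq z_j$, so by irreducibility it equals $M$. Thus the classes are open, and there is only one.
\end{proof}

\subsection{Proof of Theorem \ref{thm:examples}}
For (1), take $d=3$. Choose $y,z$ so that their six entries are distinct, and choose $x$ regular and small. Then case (i) applies and $b$ is Anosov. An invariant probability measure would project to an $SL(6,\R)$-invariant one on the Grassmannian, and there is none.

For (2), take a representation $\pi:G\to SL(n,\R)$ with finite kernel and with $\pi(A)$ diagonal, and an element $a\in A\setminus\{e\}$. Let $d=kn$. Map $G$ to $G_d$ by
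\[
\big(\pi\oplus 1_{2d-n},\ \pi^{\oplus k},\ (\pi^*)^{\oplus k}\big).
\]
For the image of $a$, neither $\sum|x_i|$ nor the set of differences in Lemma \ref{lem:example} depends on $k$. So case (ii) applies for large $k$. If $G=SL(n,\R)$, let $\pi$ be the standard representation and choose $a$ with $x_i+x_j\neq0$ for all $i,j\le n$. Then case (i) applies for large $k$.

The recurrent points of a positive diagonal matrix on the Grassmannian are its fixed points. For the image of $a$ these form a null set. By Poincar\'e recurrence, $a$ preserves no absolutely continuous probability measure on the Grassmannian, and hence none on $X_d$. \qed

\part{Background and preliminaries}\label{part:background}

\section{Dynamical preliminaries}

\subsection{Growth of cocycles}\label{sec:growth}
Let $\tau$ be a continuous linear cocycle over a homeomorphism of $X$. Then $\lim\frac1n\log\max_x\|\tau_n(x)\|$ is the largest Lyapunov exponent of an ergodic invariant measure \cite{Sch}. In particular, $\tau$ is subexponential if and only if all exponents of all ergodic measures vanish. Suppose that $\tau$ comes from an element of an $A$-action on a vector bundle. Then it suffices to consider ergodic $A$-invariant measures. Indeed, the integrated top exponent is affine, upper semicontinuous and $A$-invariant, so averaging over $A$ does not lower it.

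By Bochi and Gourmelon \cite[Theorem A]{BG}, if the ratio of the $(j+1)$st to the $j$th singular value of $\tau_n(x)$ decays exponentially, uniformly in $x$, then $\tau$ has a dominated splitting of index $j$. Dominated splittings of smooth cocycles over diffeomorphisms are H\"older.

\subsection{Unstable discs}\label{sec:discs}
Let $a$ satisfy (SC). Fix a Riemannian metric and $c_0>0$ such that $a$ contracts stable leaves, and $a^{-1}$ contracts unstable leaves, by the factor $e^{-c_0}$. Write $W^u_\delta(x)$ for the $\delta$-ball in the unstable leaf, and $m^u$ for the leaf volume. Fix a small $\delta_0>0$ and let $\mc R=\{(x,y):y\in W^u_{3\delta_0}(x)\}$. We use the following standard facts \cite{BP,HPS,PSW,KSa}.
\begin{itemize}
\item[(U1)] $E^u$ is H\"older, and the local unstable leaf depends H\"older continuously on its base point in the $C^1$ topology.
\item[(U2)] (Absolute continuity.) The flip $(x,y)\mapsto(y,x)$ multiplies the measure $dm^u(y)\,dm(x)$ on $\mc R$ by a H\"older function which is bounded away from zero.
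\item[(U3)] A H\"older subexponential cocycle $\tau$ on a bundle $\mc T$ has holonomies $\Hol_{y,x}:\mc T_y\to\mc T_x$. They are H\"older on $\mc R$ and satisfy $\Hol_{x,x}=\mathrm{Id}$ and $\tau(x)\Hol_{y,x}=\Hol_{ay,ax}\tau(y)$. For a positive scalar cocycle they are positive scalars.
\end{itemize}

The next lemma is the usual proof of absolute continuity, stopped at time $n$. It does not require $E^s\oplus E^c$ to be integrable.

\begin{lemma}\label{lem:compare}
There is $\theta_0>0$ such that for each $\ve>0$ there is $C_\ve$ with the following property. If $r:=C_\ve e^{\ve n}\dist(x,x')^{\theta_0}\le1$, then there is a $C^1$ embedding $\iota:W^u_{2\delta_0}(x)\to W^u_{3\delta_0}(x')$ whose image contains $W^u_{\delta_0}(x')$, and such that
\[
|\log\Jac\iota|\le r,\qquad \dist(a^ky,a^k\iota(y))\le r\quad(0\le k\le n).
\]
\end{lemma}

\begin{proof}
A change of metric only affects the constants. So we may assume that $a$ expands $E^u$ and that $\|Da|_{E^s\oplus E^c}\|<e^\ve$. Take a smooth distribution $E$ close to $E^s\oplus E^c$. Let $D,D'$ be pieces of unstable leaves. Call $D'$ an \emph{$s$-graph} over $D$ if it is the image of $p(y)=\exp_yv(y)$, where $v$ is a $C^1$ section of $E|_D$ with $\|v\|\le s$. Both pieces are tangent to $E^u$. Hence $|\log\Jac p|\le Cs^\theta$ for small $s$, where $\theta$ is the exponent in (U1).

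Use the exponential map of $E$ to get coordinates around $D$ and $aD$. Along the zero section the derivative of $a$ is block triangular, and its normal block has norm less than $e^\ve$. So for small $s$, the set $aD'$ contains an $e^\ve s$-graph $p'$ over $aD$ with a collar of width $Cs$ removed. Moreover $p'(ay)$ is within leaf distance $Cs$ of $ap(y)$.

By (U1), $W^u(x')$ contains an $s_0$-graph $p_0$ over $W^u_{5\delta_0/2}(x)$ with $s_0=C\dist(x,x')^\theta$. Iterating gives $s_k$-graphs $p_k$ for $k\le n$, with $s_k=e^{\ve k}s_0$. Pulled back to time $0$, the removed collars have total width at most $Cs_n$. Put $\iota=a^{-n}p_na^n$. Since $a^{-1}$ contracts leaves, $a^k\iota(y)$ is within $Cs_n$ of $p_k(a^ky)$. This gives the distance bound and the assertion about the image. Finally, with $J^u=\Jac(Da|_{E^u})$,
\[
\log\Jac\iota(y)=\log\Jac p_n(a^ny)+\sum_{k<n}\big(\log J^u(a^ky)-\log J^u(a^k\iota (y))\big)=O\big((n+1)s_n^\theta\big).
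\]
The lemma follows with $\theta_0=\theta^2$, after renaming $\ve$.
\end{proof}

\subsection{Some regularity theorems}

\begin{theorem}[Journ\'e \cite{Jo}]\label{thm:journe}
A function which is uniformly $C^\infty$ along two complementary continuous foliations with uniformly $C^\infty$ leaves is $C^\infty$, with uniform bounds.
\end{theorem}

\begin{theorem}[\cite{RSS}, {\cite[Theorem B]{Wi}}]\label{thm:rss}
Let $N$ be a locally compact subset of a smooth manifold. Suppose that any point of $N$ can be sent to any other by a local $C^\infty$ diffeomorphism of the manifold which locally preserves $N$. Then $N$ is a $C^\infty$ submanifold.
\end{theorem}

\begin{theorem}[\cite{HPS,Br,HHU}]\label{thm:center}
Let $b$ be a $C^\infty$ partially hyperbolic diffeomorphism which preserves a continuous metric on $E^c$. Then $E^c$ and $E^c\oplus E^u$ integrate uniquely to continuous foliations with uniformly $C^\infty$ leaves. The summands of a dominated splitting of any $C^\infty$ linear cocycle over $b$ are uniformly $C^\infty$ along center leaves.
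\end{theorem}

The two smoothness assertions come from $r$-normal hyperbolicity and from the $C^r$ section theorem of \cite{HPS}. Both apply for every $r$, since $b$ is isometric along the center.

\section{Algebraic preliminaries}

\subsection{Superrigidity and matrix coefficients}

\begin{theorem}[Cocycle superrigidity \cite{Zi,FM,FH}]\label{thm:zimmer}
Let $\mu$ be an ergodic $G$-invariant probability measure and let $\mc E$ be a $G$-bundle. There are a representation $\rho$ of $G$ on a Euclidean space $V$ and measurable isomorphisms $\sigma(x):V\to\mc E_x$ such that, for each $g$ and almost every $x$,
\begin{equation}\label{eq:zimmer}
g_x\,\sigma(x)=\sigma(gx)\,\rho(g)\,\kappa(g,x).
\end{equation}
Here $\kappa$ is a cocycle with values in the group $K_0$ of orthogonal maps commuting with $\rho(G)$.
\end{theorem}

By the unitary trick we may choose the inner product so that, in addition, $\rho(K_G)$ is orthogonal and $\rho(\mf p)$ is symmetric. We always do so.

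\begin{theorem}[\cite{Co,CHH,KS1,KM}]\label{thm:decay}
Let $a\in A\setminus\{e\}$ and $\theta\in(0,1]$. There are $C,c>0$ such that the following holds for every unitary representation $\pi$ of $G_a$. If $\Pi$ is the orthogonal projection onto the invariant vectors, then
\[
|\langle\pi(a^n)v-\Pi v,w\rangle|\le Ce^{-c|n|}\,|v|_\theta\,|w|_\theta\qquad(n\in\Z),
\]
where $|v|_\theta=\|v\|+\sup_{k\in K_G\cap G_a}\|\pi(k)v-v\|/\dist(k,e)^\theta$.
\end{theorem}

This is usually stated for a simple group and for vectors which are smooth under $K_G$. H\"older vectors are handled by mollifying. For several factors, split $\ker\Pi$ into finitely many subrepresentations, on each of which some simple factor has no invariant vector, and use that factor.

\subsection{Bounding a frame on lowest eigenspaces}
Let $\rho$ be as above, $d=\dim V$ and $a\in A$. Let $V_j\subset\bigwedge^jV$ be the eigenspace of $\bigwedge^j\rho(a)$ with the smallest eigenvalue, and let $R_j$ be the $G$-submodule it generates. Let $U^+$ and $U^-$ be the subgroups of $G$ expanded and contracted by conjugation by $a$. Then $Z_G(a)U^-$ preserves $V_j$, and $U^+Z_G(a)U^-$ is open. So $R_j$ is spanned by the translates of $V_j$ under any nonempty open subset of $U^+$.

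\begin{lemma}\label{lem:convex}
There is $C$ such that every $L\in GL(V)$ with $|\det L|=1$ satisfies
\[
\log\|L^{\pm1}\|\le 1+C\max_j\log^+\big\|(\textstyle\bigwedge^jL)|_{R_j}\big\|.
\]
\end{lemma}

\begin{proof}
By polar decomposition we may take $L=e^{sD}$, with $s\ge0$ and $D$ symmetric, traceless and of norm one. The function $f(D,s)=\max_j\log\|(\bigwedge^je^{sD})|_{R_j}\|$ is continuous, convex in $s$, and zero at $s=0$. So it suffices to prove that $f(D,1)>0$ for every $D$. Compactness then gives $f(D,s)\ge cs$ for $s\geq1$.

Suppose that $f(D,1)\le0$. For $k\in K_G$ let $S_k=\rho(\Ad(k)\log a)$. Take any orthonormal eigenbasis $e_1,\dots,e_d$ of $S_k$, with eigenvalues $t_1\le\dots\le t_d$. Then $w_j=e_1\wedge\dots\wedge e_j$ lies in $R_j$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
s_j:=\sum_{i\le j}\langle De_i,e_i\rangle\le\log\|(\textstyle\bigwedge^je^{D})w_j\|\le0 .
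\end{equation}
Equality holds on the left only if $w_j$ is an eigenvector, that is, only if $D$ preserves the span of $e_1,\dots,e_j$. Since $s_d=0$, summation by parts gives
\[
\tr(DS_k)=-\sum_{j<d}(t_{j+1}-t_j)s_j\ge0.
\]
The average of $S_k$ over $K_G$ is zero, because $\mf p$ has no nonzero $K_G$-fixed vector. Hence $\tr(DS_k)=0$ for all $k$, and $s_j=0$ whenever $t_j<t_{j+1}$. It follows that $D$ preserves each eigenspace of $S_k$ and has trace zero on it. Now choose the basis so that in each eigenspace it begins with a top eigenvector of $D$. Then \eqref{eq:jensen} shows that $D\le0$ on each eigenspace. So $D=0$, a contradiction.
\end{proof}

\part{Construction of the invariant volume}\label{part:volume}

\section{Consequences of total partial hyperbolicity}\label{sec:jacobian}

\begin{proposition}\label{prop:jacobian}
If the action is totally partially hyperbolic, then some $a\in A$ with $G_a=G$ satisfies {\rm(SC)} and {\rm(SJ)}.
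\end{proposition}

\begin{proof}
We identify $A$ with $\mf a$, and give $\mf a^*$ an inner product invariant under the Weyl group $W$. The first two steps are close to \cite[\S5.2]{DSVX}.

\emph{Step 1: the coarse splitting.} A dominated splitting is determined by the dimensions of its summands, so it is preserved by commuting diffeomorphisms. Hence the splittings of our dense set of elements have a common refinement
\[
TX=E^c\oplus\bigoplus_{\lambda\in\Delta}E_\lambda,
\]
which is continuous and $A$-invariant. Each element of the dense set contracts or expands each $E_\lambda$. This determines the signs of the Lyapunov functionals on $E_\lambda$. So these functionals, for all ergodic $A$-invariant measures, are positive multiples of a single unit vector $\lambda\in\mf a^*$. Different summands give different vectors, and we use them as labels.

\emph{Step 2: the center.} Let $\chi$ be a Lyapunov functional on $E^c$, and let $t\lambda$ be one on $E_\lambda$ for the same measure. By domination, $\chi\le t\lambda$ where $\lambda>0$ and $\chi\ge t\lambda$ where $\lambda<0$. So $\chi$ vanishes on $\ker\lambda$, for every $\lambda\in\Delta$. If $\Delta$ spanned a line, this line would be the span of all functionals of all ergodic measures. It would then be $W$-invariant, which is impossible as $G$ has no factor of rank one. Hence $\chi=0$.

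By Section \ref{sec:growth}, each $b\in A$ is subexponential on $E^c$. It contracts $E_\lambda$ if $\lambda(b)<0$ and expands it if $\lambda(b)>0$. So $E_\lambda$ consists exactly of the vectors which are exponentially contracted by every $b$ with $\lambda(b)<0$. Therefore $\Delta$ is $W$-invariant, and a representative of $w\in W$ maps $E_\lambda$ to $E_{w\lambda}$.

\emph{Step 3: symmetry of the exponents.} Fix an ergodic $A$-invariant measure $\nu$. Let $c(\lambda)\lambda$ be the sum of its functionals on $E_\lambda$, with multiplicities. We claim that $c$ is $W$-invariant.

Let $\alpha$ be a root not proportional to $\lambda$, and choose $b\in\ker\alpha$ with $\lambda(b)\ne0$. The reflection $w_\alpha$ has a representative $\exp Y$ with $Y\in\mf g_\alpha+\mf g_{-\alpha}$. Each $\exp(tY)$ commutes with $b$. So $F_t=\exp(tY)_*E_\lambda$ is a continuous path of $b$-invariant subbundles from $E_\lambda$ to $E_{w_\alpha\lambda}$. Let $\nu'$ be a typical ergodic component of $\nu$ for $b$. The number
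\[
\int\log\Jac(Db|_{F_t})\,d\nu'
\]
depends continuously on $t$. It is a sum of some of the Lyapunov exponents of $\nu'$, so it takes finitely many values and is constant. Thus $c(\lambda)\lambda(b)=c(w_\alpha\lambda)\,(w_\alpha\lambda)(b)$. Since $(w_\alpha\lambda)(b)=\lambda(b)\neq0$, we get $c(w_\alpha\lambda)=c(\lambda)$.

Now let $\alpha$ be proportional to $\lambda$. It lies in an irreducible root subsystem of rank two. The orbit of $\lambda$ under the Weyl group of this subsystem is a square or a regular hexagon. Adjacent vertices are exchanged by the reflection in a root proportional to neither of them. By the previous case $c$ is constant on the vertices, so $c(-\lambda)=c(\lambda)$. This proves the claim.

The sum $\sum_\lambda c(\lambda)\lambda$ of all the functionals of $\nu$ is therefore fixed by $W$, and so it is zero. By Section \ref{sec:growth}, every element of $A$ satisfies (SJ). Any $a$ in the dense set with $G_a=G$ has the required properties.
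\end{proof}

\section{Regularity of invariant vectors}\label{sec:volume}

In this section $a\in A$ satisfies (SC), and $\|\cdot\|_\theta$ is the H\"older norm.

\subsection{Averaging over unstable discs}
Let $\mc T$ be a smooth Riemannian vector bundle over $X$, and let $\tau(x):\mc T_x\to\mc T_{ax}$ be a H\"older subexponential cocycle. Let $\omega_x$ be the probability measure on $W^u_{\delta_0}(x)$ whose density with respect to $m^u$ is proportional to $\delta_0$ minus the leaf distance to $x$. For a section $s$ put
\[
Ts(x)=\tau(x)^{-1}s(ax),\qquad \mc As(x)=\int\Hol_{y,x}s(y)\,d\omega_x(y).
\]
Write $(s,\varphi)=\int\langle s,\varphi\rangle\,dm$. By (U1)--(U3), the adjoint $\mc A^*$ is again an integral over unstable discs against a H\"older kernel. So it maps Lipschitz sections boundedly to H\"older sections.

\begin{proposition}\label{prop:regularity}
Suppose that to each H\"older section $s$ there is associated an integrable section $\Pi s$, and that for every $\theta>0$ there are $C,c>0$ with
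\begin{equation}\label{eq:weak}
|(T^ns-\Pi s,\varphi)|\le Ce^{-c|n|}\|s\|_\theta\|\varphi\|_\theta\qquad(n\in\Z).
\end{equation}
Then $\Pi s$ agrees almost everywhere with a H\"older section. Moreover, with other constants depending on $\theta$,
\begin{equation}\label{eq:uniform}
\|\mc AT^ns-\Pi s\|_\infty\le Ce^{-cn}\|s\|_\theta\qquad(n\ge0).
\end{equation}
\end{proposition}

\begin{proof}
Normalize so that $\|s\|_\theta=1$. We first claim that there is $\theta'>0$ such that
\begin{equation}\label{eq:holder}
\|\mc AT^ns\|_{\theta'}\le C_\ve e^{\ve n}\qquad\text{for all }\ve>0,\ n\geq 0.
\end{equation}
The bound on the supremum is clear. It also bounds the H\"older quotient at pairs $x,x'$ to which Lemma \ref{lem:compare} does not apply. For the other pairs, change variables by $\iota$ in the integral defining $\mc AT^ns(x')$. The kernels, including the Jacobian of $\iota$, then differ by at most a constant times a fixed power of $r$. The same holds for $s(a^ny)$ and $s(a^n\iota(y))$. A telescoping sum shows that $\tau_n(y)^{-1}$ and $\tau_n(\iota(y))^{-1}$ differ by at most $nC_\ve e^{\ve n}$ times a fixed power of $r$. None of these powers depends on $\ve$, so \eqref{eq:holder} follows.

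Let $\zeta_n=\mc AT^{n+1}s-\mc AT^ns$. By \eqref{eq:weak}, every Lipschitz $\varphi$ satisfies
\[
|(\zeta_n,\varphi)|=|(T^{n+1}s-T^ns,\mc A^*\varphi)|\le Ce^{-cn}\|\varphi\|_{\rm Lip}.
\]
Take for $\varphi$ bump sections of mass one supported in $r$-balls. Together with \eqref{eq:holder} this gives
\[
\|\zeta_n\|_\infty\le C_\ve e^{\ve n}r^{\theta'}+Cr^{-\dim X-1}e^{-cn}.
\]
Choose $r$ with $r^{\dim X+1}=e^{-cn/2}$, and then choose $\ve$ small. We conclude that $\mc AT^ns$ converges uniformly and exponentially fast. By interpolation with \eqref{eq:holder}, the limit $s_\infty$ is H\"older. It satisfies $(s_\infty,\varphi)=(\Pi s,\mc A^*\varphi)$.

To identify the limit we use negative times. For $y\in W^u_{\delta_0}(x)$,
\[
\Hol_{y,x}T^{-n}s(y)-T^{-n}s(x)=\tau_n(a^{-n}x)\big(\Hol_{a^{-n}y,a^{-n}x}s(a^{-n}y)-s(a^{-n}x)\big).
\]
The bracket is exponentially small and $\tau$ is subexponential. So $\mc AT^{-n}s-T^{-n}s\to0$ uniformly. Pairing with $\varphi$ and using \eqref{eq:weak} gives $(\Pi s,\mc A^*\varphi)=(\Pi s,\varphi)$. Hence $s_\infty=\Pi s$.
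\end{proof}

\subsection{The volume}

\begin{proposition}\label{prop:volume}
If $a$ satisfies {\rm(SC)} and {\rm(SJ)}, then $G_a$ preserves a probability measure $\mu$ with positive H\"older density. If {\rm(IND)} also holds, then $\mu$ is $G$-invariant and $a$-ergodic, and
\begin{equation}\label{eq:equi}
\int_{W^u_{\delta_0/2}(x)}F\circ a^n\,dm^u\le C\int F\,d\mu+Ce^{-cn}\|F\|_{\rm Lip}
\end{equation}
for every $x\in X$, every $n\ge0$ and every Lipschitz function $F\ge0$.
\end{proposition}

\begin{proof}
The formula $\pi(g^{-1})F=(\Jac g)^{1/2}\,F\circ g$ defines a unitary representation of $G_a$ on $L^2(m)$. Let $\Pi$ be the projection onto its invariant vectors. The operator $T=\pi(a^{-1})$ comes from the scalar cocycle $(\Jac a)^{-1/2}$, which is subexponential by (SJ). Theorem \ref{thm:decay} gives \eqref{eq:weak}. So $h=\Pi1$ is H\"older. The holonomies are positive, and hence \eqref{eq:uniform} gives
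\[
h\ge\mc AT^n1-Ce^{-cn}\ge C_\ve^{-1}e^{-\ve n}-Ce^{-cn}.
\]
The right side is positive if $\ve<c$ and $n$ is large. Let $\mu$ be the normalization of $h^2m$. It is $G_a$-invariant.

Assume (IND). For H\"older $F$, the function $\Pi(hF)/h$ is continuous and $G_a$-invariant. So it is constant, and pairing with $h^2$ shows that the constant is $\int F\,d\mu$. Since $T^n(hF)=h\cdot F\circ a^n$, \eqref{eq:weak} shows that $a$ is mixing, and \eqref{eq:uniform} gives \eqref{eq:equi}. The simple factors outside $G_a$ commute with $a$. They send $\mu$ to equivalent $a$-invariant probability measures, so by ergodicity they preserve $\mu$.
\end{proof}

The three hypotheses are the same for $a$ and $a^{-1}$. So \eqref{eq:equi} also holds for $a^{-n}$ and stable discs.

\part{Smooth superrigidity and the homogeneous model}\label{part:regularity}

In this part $a$ satisfies (SC), (SJ) and (IND), and $\mu$ is given by Proposition \ref{prop:volume}.

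\section{Continuity of the superrigidity data}\label{sec:continuity}

Let $\mc E$ be a $G$-bundle and apply Theorem \ref{thm:zimmer}. Using $\sigma(x)$, transport $\rho$ and the inner product of $V$ to a representation $\rho_x$ and an inner product $q_x$ on $\mc E_x$. Then
\begin{equation}\label{eq:equivariance}
g_x\,\rho_x(Y)\,g_x^{-1}=\rho_{gx}(\Ad(g)Y)\qquad(Y\in\mf g).
\end{equation}
The \emph{noise cocycle}
\[
\tau(g,x)=g_x\,\rho_x(g)^{-1}=\sigma(gx)\kappa(g,x)\sigma(x)^{-1}
\]
carries $(\rho_x,q_x)$ to $(\rho_{gx},q_{gx})$.

\begin{proposition}\label{prop:continuous}
After a change on a null set, $\rho_x$ and $q_x$ are H\"older in $x$, and $q_x$ is positive definite for every $x$.
\end{proposition}

Fix a smooth $K_G$-invariant metric on $\mc E$. It suffices to treat $\mc E\oplus\mc E^*$ with the frame formed by $\sigma$ and its dual. So we may assume that $|\det\sigma|=1$ and $|\det g_x|=1$. Let $d$ be the rank of the bundle, and put
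\[
\psi(x)=\log\max\big(\|\sigma(x)\|,\|\sigma(x)^{-1}\|\big).
\]
By \eqref{eq:zimmer}, $\psi$ is $K_G$-invariant. So Theorem \ref{thm:decay} applies to the indicator functions of the sets $\{\psi>t\}$, and their norms $|\cdot|_\theta$ are at most $1$.

\subsection{Tail estimates}

\begin{lemma}\label{lem:tail}
There are $C,c>0$ such that $\mu\{\psi>t\}\le Ce^{-ct}$ for all $t\ge0$.
\end{lemma}

\begin{proof}
By property (T) and ergodicity, there are a compact set $\Omega\subset G$ and $\eta>0$ with the following property: if $\mu(B)\le\frac12$, then $\mu(gB\setminus B)\ge\eta\mu(B)$ for some $g\in\Omega$. By \eqref{eq:zimmer}, $|\psi\circ g-\psi|\le C$ for $g\in\Omega$. Hence $\mu\{\psi>t-C\}\ge(1+\eta)\mu\{\psi>t\}$ for all large $t$.
\end{proof}

This says nothing about an individual unstable disc, since $\psi$ is only measurable. We therefore introduce the continuous functions
\[
\beta_n(x)=\max_{1\le j\le d}\ \log\frac{\|(\bigwedge^ja^n_x)^{-1}\|}{\|\bigwedge^j\rho(a)^{-1}\|^n}.
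\]
They satisfy $\beta_{n+k}\le\beta_n+\beta_k\circ a^n$. For some constant $C_1$ we have $0\le\beta_n\le C_1n$, and $\beta_n$ has Lipschitz constant at most $e^{C_1n}$. By \eqref{eq:zimmer}, $\beta_n\le d(\psi+\psi\circ a^n)$ almost everywhere.

\begin{lemma}\label{lem:deviation}
For each $\ve>0$ there are $C,c>0$ such that, for all $x$ and $N$,
\[
m^u\{y\in W^u_{\delta_0/2}(x):\beta_N(y)>\ve N\}\le Ce^{-cN}.
\]
\end{lemma}

\begin{proof}
We may assume that $\ve<C_1$ and that $N$ is large. Let $l=\lfloor\eta N\rfloor$, where $0<\eta\le\ve/(4C_1)$. Write $N=k_0+pl$ with $\ve N/(4C_1)\le k_0\le\ve N/(2C_1)$. If $\beta_N(y)>\ve N$, then subadditivity gives $\beta_l(a^{k_0+il}y)>\ve l/2$ for some $0\le i<p$.

The function $F=\min(1,\max(0,\beta_l-\ve l/2+1))$ dominates the indicator of $\{\beta_l>\ve l/2\}$. By Lemma \ref{lem:tail}, $\int F\,d\mu\le Ce^{-c\ve l}$. By \eqref{eq:equi}, the measure in question is at most $CN(e^{-c\ve l}+e^{C_1l-ck_0})$. This is exponentially small in $N$ if $\eta$ is small enough.
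\end{proof}

\subsection{Shadowing by orbits with tame ends}
With $c_0$ as in Section \ref{sec:discs}, define a metric on $X$ by
\[
\dist_n(x,y)=\max_{0\le k\le n}e^{c_0\min(k,n-k)}\dist(a^kx,a^ky).
\]

\begin{proposition}\label{prop:shadow}
Let $\ve>0$. If $n$ is large enough, then for every $x\in X$ there is a set of positive measure of points $y$ such that
\[
\dist_n(x,y)\le1,\qquad\psi(y)\le\ve n,\qquad\psi(a^ny)\le\ve n .
\]
\end{proposition}

\begin{proof}
Let $B(r)$ be the $\dist_n$-ball of radius $r$ about $x$. There is a constant $C_2$ such that $\dist_n(y,y')\le e^{C_2n}\dist(a^ky,a^ky')$ for $k=0$ and for $k=n$, and such that $\mu(B(\frac12))\ge e^{-C_2n}$. By the choice of $c_0$,
\begin{equation}\label{eq:saturate}
\dist_n(y,y')\le\delta\quad\text{if }y'\in W^s_\delta(y)\text{ or }a^ny'\in W^u_\delta(a^ny).
\end{equation}
Put $N=Mn$, with the integer $M$ chosen below, and let
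\[
Z=Z_1\cup Z_2,\qquad Z_1=\{\beta_N>\ve n\},\qquad Z_2=\{\psi\circ a^N>\ve n\}.
\]

\emph{Step 1.} We claim that there is $c_1>0$, independent of $\delta$, such that for $0<\delta\le\delta_0/2$ and $r\ge\frac12$,
\begin{equation}\label{eq:bad}
\mu(a^nB(r)\cap Z)\le C_\delta\, e^{-c_1n}\,\mu(B(r+\delta)).
\end{equation}
By \eqref{eq:saturate}, the unstable $\delta$-discs centered in $a^nB(r)$ lie in $a^nB(r+\delta)$. So (U2) gives
\[
\mu(a^nB(r)\cap Z_1)\le C_\delta\int_{a^nB(r+\delta)}m^u(W^u_\delta(z)\cap Z_1)\,d\mu(z).
\]
Lemma \ref{lem:deviation}, applied with $\ve/M$, bounds the integrand. For $Z_2$, take a function $0\le\varphi\le1$ which equals $1$ on $a^nB(r)$, vanishes off $a^nB(r+\delta)$, and has Lipschitz constant at most $e^{C_2n}/\delta$. By Theorem \ref{thm:decay},
\[
\mu(a^nB(r)\cap Z_2)\le\int_{Z_2}\varphi\,d\mu\le\mu(B(r+\delta))\,\mu\{\psi>\ve n\}+C_\delta\, e^{C_2n-cMn}.
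\]
Fix $M$ with $cM\ge2C_2+1$. Then the last term is at most $C_\delta e^{-n}\mu(B(\frac12))$, and \eqref{eq:bad} follows from Lemma \ref{lem:tail}. Exchanging $a$ with $a^{-1}$ gives the same estimate for $B(r)$ and the corresponding backward set. We take $c_1$ to work for both.

\emph{Step 2: a radius at which the balls grow slowly.} Fix an integer $p\ge2C_2/c_1$ such that $\delta:=1/(4p)\le\delta_0/2$. Since $\mu(B(1))\le e^{C_2n}\mu(B(\frac12))$, one of the radii $r=\frac12+2i\delta$ with $0\le i<p$ satisfies
\begin{equation}\label{eq:slow}
\mu(B(r+2\delta))\le e^{c_1n/2}\mu(B(r)).
\end{equation}

\emph{Step 3: bounding the frame.} The vector fields of $U^+$ are exponentially contracted by $a^{-1}$, so by (SC) they lie in $E^u$. Take a ball $U_\delta\subset U^+$, in exponential coordinates, such that $uz\in W^u_\delta(z)$ for all $z\in X$ and $u\in U_\delta$. Each such $u$ preserves $\mu$ and maps $a^nB(r)$ into $a^nB(r+\delta)$. By \eqref{eq:bad} and \eqref{eq:slow},
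\[
\mu\{z\in a^nB(r):uz\in Z\}\le C_\delta\, e^{-c_1n/2}\mu(B(r)).
\]
By Fubini's theorem, all $z\in a^nB(r)$ outside a subset of exponentially small relative measure have the following property: for at least half of all $u\in U_\delta$, we have $uz\notin Z$ and \eqref{eq:zimmer} holds for the pair $(a^Nu,z)$. For such $z$ and $u$,
\[
\sigma(z)\rho(u)^{-1}=u_z^{-1}\,(a^N_{uz})^{-1}\,\sigma(a^Nuz)\,\kappa(a^Nu,z)\,\rho(a)^N .
\]
Apply the $j$th exterior power to a unit vector $w\in V_j$. The last factor multiplies $w$ by $\|\bigwedge^j\rho(a)^{-1}\|^{-N}$. Therefore
\[
\big\|\textstyle\bigwedge^j\big(\sigma(z)\rho(u)^{-1}\big)w\big\|\le Ce^{\beta_N(uz)+j\psi(a^Nuz)}\le Ce^{(d+1)\ve n}.
\]
The vector on the left is a polynomial in $u$ of bounded degree. By the Remez inequality, a bound on half of $U_\delta$ extends to all of $U_\delta$, up to a constant factor. The vectors $\bigwedge^j\rho(u)^{-1}w$ span $R_j$. Hence $\|(\bigwedge^j\sigma(z))|_{R_j}\|\le C_\delta e^{(d+1)\ve n}$, and Lemma \ref{lem:convex} gives
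\[
\psi(z)\le C\ve n+C_\delta,
\]
with $C$ depending only on $\rho$ and $a$.

The same argument with $a^{-1}$ and $U^-$ gives this bound on $B(r)$, again outside a subset of exponentially small relative measure. So for large $n$ it holds at both $y$ and $a^ny$ for most $y\in B(r)$. As $\ve$ was arbitrary, the proposition follows.
\end{proof}

\subsection{Uniform exponents}\label{sec:uniform}

\begin{lemma}\label{lem:uniform}
For each $j$, the functions $\frac1n\log\|\bigwedge^ja^n_x\|$ converge to $\ell:=\log\|\bigwedge^j\rho(a)\|$ uniformly on $X$.
\end{lemma}

\begin{proof}
Write $P_n(x)=\bigwedge^ja^n_x$. Embed the bundle isometrically in a trivial one and extend $P_1$ by zero on the orthogonal complement. Then $P_1$ is a Lipschitz matrix function. Let $\ell^*=\inf_n\frac1n\log\max_x\|P_n(x)\|$, so that $\|P_n\|\le C_\ve e^{(\ell^*+\ve)n}$. Clearly $\ell^*\ge\ell$.

Fix $\eta\in(0,1]$, then $\ve>0$ much smaller than $c_0\eta$, and put $l=\lceil\eta n\rceil$. Given $x$, apply Proposition \ref{prop:shadow} to $a^{-l}x$ with length $n+2l$. We obtain a point $y$ with $\dist(a^kx,a^ky)\le e^{-c_0l}$ for $0\le k\le n$. By \eqref{eq:zimmer}, it can be chosen so that
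\begin{equation}\label{eq:ends}
\big|\log\|P_{n+2l}(a^{-l}y)\|-\ell(n+2l)\big|\le C\ve n .
\end{equation}
The identity
\[
P_n(x)-P_n(y)=\sum_{k<n}P_{n-k-1}(a^{k+1}x)\big(P_1(a^kx)-P_1(a^ky)\big)P_k(y)
\]
gives
\begin{equation}\label{eq:telescope}
\|P_n(x)-P_n(y)\|\le C_\ve\, n\,e^{(\ell^*+\ve-c_0\eta)n}.
\end{equation}

First choose $x$ with $\|P_n(x)\|\ge e^{\ell^*n}$. For large $n$, \eqref{eq:telescope} and \eqref{eq:ends} give
\[
\tfrac12e^{\ell^*n}\le\|P_n(y)\|\le e^{Cl}\|P_{n+2l}(a^{-l}y)\|\le e^{(\ell+C\eta+C\ve)n}.
\]
Since $\eta$ and $\ve$ can be arbitrarily small, $\ell^*=\ell$. This is the upper bound.

Now let $x$ be arbitrary and take $\eta=1$. Apply the upper bound to the first and last $l$ steps:
\[
\|P_{n+2l}(a^{-l}y)\|\le C_\ve e^{2(\ell+\ve)l}\|P_n(y)\|.
\]
With \eqref{eq:ends} this gives $\|P_n(y)\|\ge C_\ve^{-1}e^{(\ell-C\ve)n}$. The error in \eqref{eq:telescope} is exponentially smaller. So for large $n$, half of this lower bound holds for $\|P_n(x)\|$.
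\end{proof}

\subsection{Proof of Proposition \ref{prop:continuous}}
By Lemma \ref{lem:uniform}, the singular values of $a^n_x$ are those of $\rho(a)^n$ up to factors $e^{o(n)}$, uniformly in $x$. By Section \ref{sec:growth} there is a H\"older dominated splitting $\mc E=\bigoplus_t\mc E_t$, indexed by the eigenvalues $t$ of $\rho(\log a)$. Every ergodic measure has the single exponent $t$ on $\mc E_t$, so $e^{-t}a|_{\mc E_t}$ is subexponential. Almost everywhere this splitting is the Oseledets splitting, which is the eigenspace decomposition of $\rho_x(\log a)$. So $\rho_x(\log a)$ is H\"older and $\tau(a,\cdot)$ is subexponential. The conjugates of $\log a$ span the Lie algebra of $G_a$. By \eqref{eq:equivariance}, $\rho_x|_{G_a}$ is H\"older in $x$. Hence so is the noise cocycle of $G_a$.

Next we show that $e^\psi\in L^p(\mu)$ for every $p<\infty$. Since $\tau(a,\cdot)$ is subexponential, $|\psi\circ a^n-\psi|\le\ve n+C_\ve$. Fix $t_0$ such that $B_0=\{\psi>t_0\}$ has measure at most $\frac12$. Let $B=\{\psi>t\}$ and $n=\lfloor(t-t_0-C_\ve)/\ve\rfloor$. Then $a^nB\subset B_0$, and Theorem \ref{thm:decay} gives
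\[
\mu(B)=\mu(a^nB\cap B_0)\le\tfrac12\mu(B)+Ce^{-cn}.
\]
So $\mu\{\psi>t\}\le C'_\ve e^{-ct/\ve}$ for every $\ve>0$, as required.

Let $\mc T=\End\mc E\oplus\Sym^2\mc E^*$. Give it the measurable metric induced by $q$, which is within a factor $Ce^{2\psi}$ of the smooth one. The noise cocycle defines a unitary representation of $G_a$ on the $L^2(\mu)$ sections of $\mc T$. By the integrability of $e^\psi$, H\"older sections form a dense subspace and satisfy $|s|_\theta\le C\|s\|_\theta$ for small $\theta$. The same holds for $\mc T^*$ and the dual representation. So for H\"older $\varphi$, the functional $(\cdot,\varphi)$ is represented by a vector whose norm $|\cdot|_\theta$ is at most $C\|\varphi\|_\theta$. Thus Theorem \ref{thm:decay} gives \eqref{eq:weak}. By Proposition \ref{prop:regularity}, the projection $\Pi$ onto invariant sections preserves H\"older regularity.

The space of invariant sections is finite-dimensional, because their pointwise inner products are constant by ergodicity. The projections of H\"older sections are dense in this space, so they fill it. It contains $q$ and each section $x\mapsto\rho_x(Y)$, $Y\in\mf g$. These sections are therefore H\"older. Finally, $q_x$ is positive semidefinite of determinant one, so it is positive definite. \qed

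\section{Smoothness of the superrigidity data}\label{sec:smooth}

By Proposition \ref{prop:continuous}, the identities of the previous section hold at every point. Every $G$-bundle $\mc E$ is a continuous direct sum of weight bundles $\mc E^\lambda$, and $b\in A$ acts on $\mc E^\lambda$ as $e^{\lambda(b)}$ times an isometry. We regard $\Sigma(x)=(\rho_x,q_x)$ as a continuous section of the smooth bundle
\[
\mc B=\Hom(\mf g,\End\mc E)\oplus\Sym^2\mc E^* .
\]

Let $b\in A$ satisfy $G_b=G$. The representation attached to $TX$ is nontrivial, since $a$ is partially hyperbolic. So $b$ is partially hyperbolic, and it is isometric on its center $E^c_b=\bigoplus_{\lambda(b)=0}(TX)^\lambda$. Theorem \ref{thm:center} gives a center foliation $W^c_b$.

\begin{lemma}\label{lem:leafwise}
The section $\Sigma$ is uniformly $C^\infty$ along $W^c_b$.
\end{lemma}

\begin{proof}
Put $\mc E_t=\bigoplus_{\lambda(b)=t}\mc E^\lambda$. These bundles are uniformly smooth along center leaves by Theorem \ref{thm:center}. The bundle map $\Phi=\tau(b,\cdot)$ equals $e^{-t}b$ on $\mc E_t$ and preserves $\Sigma$.

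We claim that for each $r$, the maps $b^n$ and $\Phi^n$ have $C^r$ norms along center leaves which are bounded independently of $n\in\Z$. Let $J^r\mc E$ be the $G$-bundle of $r$-jets of sections of $\mc E$. Let $J^r_c\mc E_t$ be the bundle of $r$-jets of sections of $\mc E_t$ along center leaves. Restriction and projection define a $b$-equivariant map $J^r\mc E\to J^r_c\mc E_t$. It is bounded and has a bounded right inverse.

Filter $J^r_c\mc E_t$ by order of vanishing. The graded pieces are $\Sym^k(E^c_b)^*\otimes\mc E_t$, and $e^{-t}b$ acts on them isometrically. So $e^{-tn}b^n$ grows at most polynomially on $J^r_c\mc E_t$, in both time directions. Now apply Proposition \ref{prop:continuous} to $J^r\mc E$. A weight bundle with $\lambda(b)\ne t$ is contracted exponentially by $e^{-tn}b^n$ in one time direction. It must therefore map to zero in $J^r_c\mc E_t$. On the remaining weight bundles $e^{-t}b$ is an isometry. Hence $e^{-tn}b^n$ is bounded on $J^r_c\mc E_t$. For the trivial line bundle, this bounds the leafwise derivatives of $b^n$. For $\mc E$ it then bounds those of $\Phi^n$. This proves the claim.

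By Theorem \ref{thm:decay}, $b$ is mixing for $\mu$. So it has a point $x_0$ with dense orbit. Given $x\in X$, choose $n_i$ with $b^{n_i}x_0\to x$. By the claim and the Arzel\`a--Ascoli theorem, a subsequence of $\Phi^{n_i}$ converges in $C^\infty$ over a fixed center disc $D$ about $x_0$. The limit is a smooth bundle isomorphism, covering a diffeomorphism from $D$ onto a neighborhood of $x$ in $W^c_b(x)$. It preserves $\Sigma$, because $\Sigma$ is continuous. Its $C^r$ norms, and those of its inverse, are bounded independently of $x$.

Taking $x\in W^c_b(x_0)$, we see that the graph of $\Sigma$ over this leaf satisfies the hypothesis of Theorem \ref{thm:rss} inside the restriction of $\mc B$. So it is a smooth submanifold. Its projection to the leaf is a smooth bijection, which has constant rank by homogeneity. Hence the projection is a diffeomorphism, and $\Sigma$ is smooth on $D$. The limit maps transport this to every $x\in X$, with uniform bounds.
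\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Choose $b_0\in A$ with $G_{b_0}=G$ on which no nonzero weight of $TX$ vanishes. Follow a generic segment from a point near $-b_0$ to $b_0$. It crosses the kernels of the nonzero weights one at a time. Intersecting $E^u_{b_0}$ with the unstable bundles of the elements met on the way gives a chain
\[
0=F_0\subset F_1\subset\dots\subset F_p=E^u_{b_0},\qquad F_i=F_{i-1}\oplus E_{\lambda_i}.
\]
Here $E_{\lambda}$ is the sum of the weight bundles for the positive multiples of $\lambda$. Each $F_i$ and each $E_{\lambda_i}$ is an intersection of unstable bundles of commuting partially hyperbolic elements. So it is tangent to a continuous foliation with uniformly smooth leaves, see \cite{KSp} and \cite[\S5.2]{DSVX}.

All simple factors have rank at least two, so the hyperplane $\ker\lambda_i$ contains an element $b$ with $G_b=G$. Then $E_{\lambda_i}\subset E^c_b$. By Lemma \ref{lem:leafwise}, $\Sigma$ is uniformly smooth along the leaves of $E_{\lambda_i}$. Theorem \ref{thm:journe} and induction on $i$ show that it is uniformly smooth along $W^u_{b_0}$. The same holds for $W^s_{b_0}$ by symmetry, and for $W^c_{b_0}$ by Lemma \ref{lem:leafwise}. We apply Theorem \ref{thm:journe} twice more, first in the center-unstable leaves and then in $X$. It follows that $\Sigma$ is $C^\infty$.

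Let $\hat X_0$ be the set of linear isometries $V\to(\mc E_x,q_x)$ which intertwine $\rho$ and $\rho_x$. It is compact and meets almost every fiber, hence every fiber. Each of its fibers is a single $K_0$-orbit. So $\Sigma$ is a smooth section of the quotient of the frame bundle by $K_0$, and $\hat X_0$ is the corresponding smooth reduction. It is invariant under \eqref{eq:twisted}, since $g\cdot f=\tau(g,x)f$.
\end{proof}

\begin{corollary}\label{cor:complement}
Every smooth $G$-invariant subbundle $\mc F$ of a $G$-bundle $\mc E$ has a smooth $G$-invariant complement.
\end{corollary}

\begin{proof}
An $A$-invariant subbundle is the sum of its intersections with the Oseledets spaces. So $\rho_x(\mf a)$ preserves $\mc F_x$ almost everywhere, and by continuity everywhere. By \eqref{eq:equivariance}, so does $\rho_x(\mf g)$. This algebra is closed under $q_x$-adjoints, so it preserves $\mc F_x^\perp$. The noise cocycle preserves $\mc F$ and $q$, and hence also $\mc F^\perp$. Therefore $g_x=\tau(g,x)\rho_x(g)$ preserves $\mc F^\perp$.
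\end{proof}

\section{Construction of the homogeneous space}\label{sec:model}

\subsection{Proof of Theorem \ref{thm:one}}
Apply Theorem \ref{thm:smooth} to $TX$. Compact Lie groups satisfy the descending chain condition. So we may choose a smooth principal subbundle $\hat X\subset\hat X_0$, invariant under \eqref{eq:twisted}, whose closed structure group $K\subset K_0$ is minimal. A connected component of $\hat X$ is again such a subbundle, so $\hat X$ is connected.

We claim that every smooth $(G\times K)$-equivariant map $F$ from $\hat X$ to a finite-dimensional $(G\times K)$-module is constant. The values of $F$ have bounded $G$-orbits. They are therefore fixed by $G$, which is generated by unipotent subgroups. So $F$ is $G$-invariant. Each continuous $K$-invariant function of $F$ descends to a continuous $G$-invariant function on $X$, and is constant by (IND). Hence $F$ takes values in a single $K$-orbit. A level set of $F$ is then a smooth $G$-invariant principal subbundle, whose structure group is a point stabilizer of that orbit. By minimality the stabilizer is $K$, which proves the claim.

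By Corollary \ref{cor:complement}, the vertical subbundle of the $G$-bundle $T\hat X/K$ has a smooth invariant complement. This is a $G$-invariant principal connection on $\hat X$. Let $\vartheta$ be the sum of its connection form and the tautological $V$-valued form. It is a coframe on $\hat X$ with values in $\mf h=\mf k\oplus V$. It is $K$-equivariant, and by \eqref{eq:twisted},
\[
g^*\vartheta=(1\oplus\rho(g))\,\vartheta .
\]
Expressing $d\vartheta$ in this coframe gives an equivariant map $\hat X\to\Hom(\bigwedge^2\mf h,\mf h)$. By the claim it is constant. So the vector fields on which $\vartheta$ is constant form a Lie algebra. They are complete, since $\hat X$ is compact. They therefore generate a connected Lie group $H$ of diffeomorphisms, acting transitively with discrete stabilizers. Thus $\hat X=H/\Lambda$ for a cocompact lattice $\Lambda$.

The form $\vartheta$ is constant on the vector fields of $\mf k$, so $K^\circ\subset H$. Evaluating $\vartheta$ on the vector fields of $\mf g$ gives an equivariant map $\hat X\to\Hom(\mf g,\mf h)$, which is constant by the claim. So $G$ acts through a homomorphism to $H$. Its image centralizes $K^\circ$, and
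\[
K^\circ\backslash H/\Lambda=\hat X/K^\circ\longrightarrow\hat X/K=X
\]
is an equivariant finite covering. \qed

\subsection{Proof of Theorem \ref{thm:total}}
Take $a$ as in Proposition \ref{prop:jacobian}. Since $G_a=G$, part (1) follows from Proposition \ref{prop:volume}. The hypothesis of part (2) is (IND), so Theorem \ref{thm:one} applies. \qed

\subsection{Proof of Corollary \ref{cor:anosov}}
In case (1), $E^c$ is spanned by vector fields which $g$ preserves. So (SC) holds, and (SJ) is clear. As $g$ is regular, $G_g=G$. A continuous $G$-invariant function is constant along the three complementary foliations given by $W^s$, $W^u$ and the orbits of $Z_G(A)$. So it is constant, and Theorem \ref{thm:one} applies.

In case (2), let $a$ be the hyperbolic part in the Jordan decomposition of $g$. After conjugating we may assume that $a\in A$. The element $g^{-n}a^n$ is a product of $O(\log(2+|n|))$ elements of a fixed compact set. So its derivative on $X$ grows at most polynomially in $n$. The bundles $E^s$, $E^c$ and $E^u$ of $g$ are preserved by $a$, which commutes with $g$. It follows that $a$ satisfies (SC) and (SJ), with the same stable and unstable foliations as $g$. Essential accessibility gives (IND), and Theorem \ref{thm:one} applies again. \qed

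\end{document}
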